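\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[ruled]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\title{Finding planted cliques in the Feige--Kilian model via axis-aligned random projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a polynomial-time algorithm that finds planted cliques of size $k\geq C\sqrt{n\log n}$ in the semirandom model of Feige and Kilian. In this model, an adversary sees the random edges that leave the clique, deletes any of them, and chooses the rest of the $n$-vertex graph freely. Earlier polynomial-time algorithms either required $k\geq n^{1/2+\epsilon}$ for a fixed $\epsilon>0$, or did not allow deletions. Our method approximates the adjacency matrix by aggregating information from selected axis-aligned random projections. Each row of the approximation has a short description, so it can explain few of the random edges, whatever the adversary does. We deduce that either the approximation or its residual yields importance scores that point towards the clique. The output is a list of at most $2n/k$ cliques that contains the planted one with high probability. The length of the list is optimal up to a constant factor, and, under the Planted Clique Hypothesis, the clique size is optimal up to a factor of order $\sqrt{\log n}$.
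\end{abstract}

\section{Introduction}

The planted clique problem \citep{Jerrum1992,Kucera1995} is a basic model for the recovery of a small structure from noisy data. A set $S$ of $k$ vertices in an Erd\H{o}s--R\'enyi graph on $n$ vertices is made into a clique, and the aim is to find it. A spectral method succeeds in polynomial time when $k$ is of order $\sqrt n$ \citep{AKS1998}; see \citet{KM2026} for recent refinements. The Planted Clique Hypothesis asserts that no polynomial-time method succeeds when $k=o(\sqrt n)$, and is the source of many computational lower bounds in Statistics \citep[e.g.][]{BR2013}.

Methods designed for this model may, however, depend on the randomness of edges that have nothing to do with the clique. To rule this out, \citet{FK2001}, following \citet{BS1995}, handed most of the graph to an adversary. More precisely, fix $p\in(0,1)$ and $S\subseteq\{1,\ldots,n\}$ with $|S|=k$, and let $R=(R_{av}:a\in S,\,v\notin S)$ have independent Bernoulli$(p)$ entries. An adversary with unlimited computing power sees $S$ and $R$, and presents us with any graph whose adjacency matrix $G$ satisfies
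\begin{equation}
\label{Eq:Model}
G_{av}=1\quad(a,v\in S),\qquad\qquad G_{av}\leq R_{av}\quad(a\in S,\ v\notin S).
\end{equation}
By convention, all diagonal entries of $G$ equal $1$. Since the adversary can create $\lfloor n/k\rfloor$ indistinguishable cliques, we ask for a short list of $k$-cliques that contains $S$. The question is whether this can be done efficiently for cliques almost as small as in the classical model \citep{Steinhardt2017,Feige2021}.

\citet{FK2001} treated cliques of size linear in $n$. Semidefinite programming later reduced the size to about $n^{2/3}$ \citep{CSV2017,MMT2020}. The strongest previous guarantee under~\eqref{Eq:Model} is due to \citet{BKS2023}, whose sum-of-squares algorithm handles $k\geq n^{1/2+\epsilon}$ in time $n^{O(1/\epsilon)}$; see \citet{KLPR2026} for related work on hypergraphs. When $k$ is within a polylogarithmic factor of $\sqrt n$, this running time is only quasi-polynomial. So is that of an exhaustive search over sets of $O(\log n)$ vertices, which returns a list of length $O(n/k)$ once $k$ exceeds a multiple of $\sqrt{n\log n}$.

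In a separate development, \citet{BBKS2024} found a greedy polynomial-time algorithm for $k$ of order $\sqrt n\log^2n$, and \citet{GW2025} sharpened its analysis to reach $\sqrt{n\log n}$. Both papers take $p=1/2$ and require \emph{equality} in the second part of~\eqref{Eq:Model}, and the case with deletions was left open. Deleting edges outside the clique might appear to be helpful, but it destroys the cancellation on which their method relies. To see this, write $g_u\in\{-1,1\}^n$ for the signed adjacency vector of a vertex $u$. The method guesses $a_1,a_2,a_3\in S$, and scores $u$ by the inner product of $g_u$ with the entrywise product of $g_{a_1},g_{a_2},g_{a_3}$. Without deletions, the expected score is about $k$ on $S$, and few other vertices score as highly. Now let the adversary take a set $D$ of $n/2$ outside vertices, and thin the edges between $S$ and $D$ at random to density $1/4$. The expected score on $S$ becomes about $k+|D|/16$. A vertex outside $S\cup D$ that is joined to a fraction $t$ of $D$ has expected score about $(1-2t)|D|/8$, and the choice $t=1/4-4k/|D|$ makes the two equal. The adversary may superimpose any number of such patterns.

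In this paper, we show that deletions can be tolerated in polynomial time at the same clique size, $k\geq C\sqrt{n\log n}$, and for every fixed $p$. Our algorithm resembles the method of \citet{GWS2020} for sparse principal component analysis. They draw groups of axis-aligned random projections, select the best projection in each group, aggregate the selected projections into importance scores, and retain the coordinates with the largest scores. In their work, the projections are low-dimensional in order to save computation. We exploit a different consequence of the low dimension: anything built from such projections has a short description, and so cannot be strongly correlated with many rows of $R$. A union bound over descriptions then takes the place of a union bound over the adversary's strategies, of which there are far too many. The algorithm is described in Section~\ref{s:method}, its guarantees are stated in Section~\ref{s:guarantees}, and the proofs are collected in Section~\ref{s:proofs}.

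Several other ideas enter the construction. Entrywise products of rows were introduced to this problem by \citet{BBKS2024}. Our fitting procedure is an energy decrement argument of the kind used by \citet{FK1999} and \citet{TTV2009}, and one of its steps is a form of calibration \citep[cf.][]{HKRR2018}. Another step truncates a column of a second moment matrix, as in \citet{CPR2016}. Counting short descriptions is the Occam argument of \citet{BEHW1987}. Finally, the completion of a clique from $O(\log n)$ of its vertices and the pruning of the list are standard \citep[e.g.][]{BKS2023}.

\paragraph{Notation.} We write $[n]:=\{1,\ldots,n\}$, and $H_a$ for row $a$ of a matrix $H$. The entrywise product is denoted by $\circ$, the entrywise positive part of $x$ by $x^+$, and the Euclidean norm of a vector or array by $\|\cdot\|$. For a tuple $T=(t_1,\ldots,t_j)$, let $H_T:=H_{t_1}\circ\cdots\circ H_{t_j}$, the empty product being the all-ones vector. For $\theta>0$, let $\lfloor x\rfloor_\theta:=\theta\,\mathrm{sgn}(x)\lfloor|x|/\theta\rfloor$. Logarithms are natural unless indicated otherwise. We use the inequality of \citet{Hoeffding1963} in the following form: for independent Bernoulli$(p)$ variables $R_v$, a non-zero vector $w$ and $t>0$,
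\begin{equation}
\label{Eq:Hoeffding}
\mathbb{P}\Bigl\{\sum_vw_v(R_v-p)\geq t\Bigr\}\leq e^{-2t^2/\|w\|^2}.
\end{equation}

\section{Clique recovery via random projections}\label{s:method}

Increasing $p$ only enlarges the set of graphs allowed by~\eqref{Eq:Model}, under the natural coupling. We therefore assume that $p=1-1/b$ for an integer $b\geq2$. Throughout, $n$ is sufficiently large in terms of $b$, and
\[
\kappa:=50b,\qquad\Lambda:=4(1+2\kappa)^5,\qquad\lambda:=\kappa^2\lceil\log n\rceil,\qquad L:=\lceil3b\log n\rceil.
\]

\subsection{Matrix approximation}\label{ss:fit}

Let $U\subseteq[n]$ have cardinality $N\geq n^{1/50}$, and let $d\in[N^{19/20},N]$. Define
\[
\ell:=\lceil N^{2/5}\rceil,\quad m:=\lceil d^{1/5}\rceil,\quad\theta:=\bigl\lceil8\sqrt{\Lambda\lambda d}\,\bigr\rceil,\quad\Gamma:=[-p,1-p]\cap(bN^2)^{-1}\mathbb{Z}.
\]
Let $\tau$ send a real number to the nearest point of $\Gamma$ (the smaller, in the case of a tie), and let it act on vectors entrywise. We are given $Y\in\Gamma^{U\times U}$ with $\|Y_a\|^2\leq d$ for all $a\in U$, and we build an approximation $P\in\Gamma^{U\times U}$, starting from $P=0$. At each moment, $H:=Y-P$ denotes the current residual, whose entries lie in $[-1,1]$. We call $\|H_a\|^2$ the \emph{error} of row $a$, and say that this row is \emph{heavy} if $b^2\|P_a^+\|^2>d/2$. There are three types of update.

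A \emph{reset} removes positive predictions that the data do not support. It applies to a heavy row with $\langle Y_a,P_a^+\rangle<\|P_a^+\|^2/4$, and replaces $P_a$ with $P_a-P_a^+$.

A \emph{sparse move} removes correlation between columns. Let $\hat\Sigma:=N^{-1}H^\top H$. The move is available if there exist $v\in U$ and $y\in\{-1,0,1\}^U$ with
\begin{equation}
\label{Eq:Sparse}
1\leq\|y\|^2\leq\ell\qquad\text{and}\qquad(\hat\Sigma y)_v\geq\kappa\|y\|,
\end{equation}
which can be checked by sorting each row of $\hat\Sigma$ by absolute value. The move replaces every $P_a$ with $\tau(P_a+\sigma_a\kappa y/\|y\|)$, where $\sigma_a\in\{-1,0,1\}$ minimises the new error of row $a$.

A \emph{projection move} removes higher-order structure. Define an array on $U^6$ by
\begin{equation}
\label{Eq:F}
F(a,T):=\bigl\lfloor\langle H_a,H_T\rangle\bigr\rfloor_\theta,\qquad a\in U,\ T\in U^5.
\end{equation}
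A \emph{projection} is a family $(t_{ij}:i\in[5],j\in[m])$ of independent, uniformly distributed elements of $U$; it restricts the columns of $H$ to these $5m$ coordinates. For $z\in[m]^5$, let $T_z:=(t_{1z_1},\ldots,t_{5z_5})$, and set
\[
D_a:=\frac1{m^5}\sum_{z\in[m]^5}F(a,T_z)H_{T_z},\qquad\nu_a:=\bigl|\{z:F(a,T_z)\neq0\}\bigr|.
\]
The projection proposes to replace $P_a$ with $\tau(P_a+D_a/\Lambda)$. Row $a$ accepts the proposal if it reduces its error by at least $\lambda\nu_a$, and is otherwise left unchanged. Thus each non-zero coefficient has to be paid for. The \emph{gain} of the projection is the total reduction in error over the rows that accept. Algorithm~\ref{Algo:Fit} combines the three updates, selecting each projection from a group of $n$.

\begin{algorithm}[htbp]
\DontPrintSemicolon
\KwIn{$U$, $d$ and $Y$ as above.}
Set $P:=0$.\;
\While{true}{
Reset every row to which a reset applies.\;
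\eIf{a sparse move is available}{
Make one sparse move.\;
}{
Compute $F$, draw $n$ independent projections, and select one with the largest gain.\;
\lIf{its gain is less than $N^{9/5}$}{exit the loop.}
Make the selected projection move.\;
}
}
\KwOut{The final $P$ and $F$.}
\caption{Pseudo-code for matrix approximation}
\label{Algo:Fit}
\end{algorithm}

\begin{lemma}
\label{Lem:Count}
In every run of Algorithm~\ref{Algo:Fit}, the error of each row is non-increasing, and hence at most $d$. There are at most $2d/\kappa^2$ sparse moves and at most $N^{1/5}$ projection moves. Each row $a$ is reset at most $4b^2$ times, and the sum of $\nu_a$ over the projection moves that it accepts is at most $d/\lambda$.
\end{lemma}

\subsection{Importance scores and recovery}

Algorithm~\ref{Algo:Screen} applies this approximation to a sequence of weighted versions of the centred adjacency matrix. The positive part of each approximation supplies the weights for the next stage, and the bound on the squared row norms of the weights halves each time. Both the weights and the arrays $F$ are turned into importance scores for the vertices. For the latter, we set $F_6:=|F|$ and aggregate over one index at a time:
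\[
F_{j-1}(T):=\|F_j(T,\cdot)\|,\qquad T\in U^{j-1},\ j=6,\ldots,1.
\]
In particular, $F_0=\|F\|$.

\begin{algorithm}[htbp]
\DontPrintSemicolon
\KwIn{$G$, and $U\subseteq[n]$ with $N:=|U|\geq n^{1/50}$.}
Let $M^{(0)}$ be the all-ones matrix on $U\times U$, and let $d_i:=2^{-i}N$.\;
\For{$i=0,1,\ldots$, as long as $d_i\geq N^{19/20}$,}{
Set $Y_{av}:=M^{(i)}_{av}(G_{av}-p)$ for $a,v\in U$.\;
Let $(P,F)$ be the output of Algorithm~\ref{Algo:Fit} for $(U,d_i,Y)$.\;
Set $M^{(i+1)}_a:=0$ if row $a$ of $P$ is heavy, and $M^{(i+1)}_a:=bP_a^+$ otherwise.\;
Record as scores all rows of $M^{(i)}$ and $M^{(i+1)}$, and all vectors $F_j(T,\cdot)$ with $j\in[6]$ and $T\in U^{j-1}$.\;
}
\KwOut{For each score and each $s\in[N]$, the set of $s$ vertices that it ranks highest.}
\caption{Pseudo-code for vertex screening}
\label{Algo:Screen}
\end{algorithm}

By induction, $M^{(i)}$ has entries in $[0,1]\cap N^{-2}\mathbb{Z}$ and satisfies $\|M^{(i)}_a\|^2\leq d_i$ for all $a$. Each $Y$ is therefore a valid input to Algorithm~\ref{Algo:Fit}.

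The complete procedure, given in Algorithm~\ref{Algo:List}, screens a bounded number of times, so as to reach a set in which $S$ has constant density. It then guesses $L$ vertices of $S$ and completes the clique.

\begin{algorithm}[htbp]
\DontPrintSemicolon
\KwIn{$G$, $k$, $b$.}
Set $\mathcal{U}_0:=\{[n]\}$ and $\mathcal{L}_0:=\emptyset$.\;
\For{$r=1,\ldots,200$}{
Let $\mathcal{U}_r$ consist of all sets output by Algorithm~\ref{Algo:Screen}, run on each $U\in\mathcal{U}_{r-1}$ with $|U|\geq n^{1/50}$.\;
}
\For{each $W\in\mathcal{U}_1\cup\cdots\cup\mathcal{U}_{200}$ with $|W|\geq L$, and $n(2^{14}b^2)^L$ times independently,}{
Draw a uniformly random $L$-subset $A$ of $W$.\;
Set $Z:=\{v\in[n]:G_{av}=1\text{ for all }a\in A\}$ and $Z':=\{v\in Z:\sum_{u\in Z}G_{uv}\geq k\}$.\;
Add $Z'$ to the set $\mathcal{L}_0$ if it is a clique of size $k$.\;
}
\KwOut{The list $\mathcal{L}$ of those members of $\mathcal{L}_0$ that meet every other member in fewer than $L$ vertices.}
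\caption{Pseudo-code for clique recovery}
\label{Algo:List}
\end{algorithm}

The running time is polynomial for every input graph. By Lemma~\ref{Lem:Count}, Algorithm~\ref{Algo:Fit} makes at most $N$ passes through its loop, each requiring $O(n^7)$ operations. Algorithm~\ref{Algo:Screen} has $O(\log n)$ stages and outputs at most $n^7$ sets, so $|\mathcal{U}_r|\leq n^{7r}$. Finally, $(2^{14}b^2)^L=n^{O(b\log b)}$. The resulting exponent is very large. We have not tried to reduce it, and do not propose the algorithm for practical use.

\section{Theoretical guarantees}\label{s:guarantees}

Let $C_0:=32(72b)^6\kappa\Lambda^{1/2}$, a constant that depends only on $b$. In our main result, the probability is over $R$ and the internal randomness of the algorithm, which is independent of $(R,G)$.

\begin{theorem}
\label{Thm:Main}
Let $n\geq n_0(b)$ and $k\geq C_0\sqrt{n\log n}$. For every $S\subseteq[n]$ with $|S|=k$ and every adversary obeying~\eqref{Eq:Model}, Algorithm~\ref{Algo:List} runs in time polynomial in $n$ and outputs a list $\mathcal{L}$ of $k$-cliques such that
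\[
\mathbb{P}(S\in\mathcal{L})\geq1-\frac1n\qquad\text{and}\qquad|\mathcal{L}|\leq\frac nk\Bigl(1-\frac{nL}{k^2}\Bigr)^{-1}\leq\frac{2n}k.
\]
\end{theorem}

In particular, the list has length at most $(1+o(1))n/k$ when $k/\sqrt{n\log n}\to\infty$. The order $n/k$ is necessary. Indeed, suppose that $S$ is uniformly distributed, and that the adversary deletes all edges leaving $S$ and makes the rest of the graph a randomly placed union of $\lfloor n/k\rfloor-1$ disjoint $k$-cliques. Then a list of length $q$ contains $S$ with probability at most $q/\lfloor n/k\rfloor$. Moreover, the classical model is a special case of~\eqref{Eq:Model} when $p=1/2$. Under the Planted Clique Hypothesis, the condition on $k$ can therefore be weakened by at most a factor of order $\sqrt{\log n}$. We do not determine whether that factor is needed.

The theorem rests on three propositions. The first makes no assumption about the graph. It says that when no projection in a group has a large gain, the residual has few large sixth-order correlations. For comparison, an array in which a constant fraction of the entries were non-zero would have squared norm at least of order $\theta^2N^6\geq N^{6.95}$.

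\begin{proposition}
\label{Prop:Flat}
For every valid input, with probability at least $1-ne^{-n^{4/5}}$, the output of Algorithm~\ref{Algo:Fit} satisfies
\begin{equation}
\label{Eq:Flat}
\|F\|^2\leq6\Lambda N^{34/5}.
\end{equation}
\end{proposition}

The second proposition shows that few clique vertices lose their weights. It uses~\eqref{Eq:Model} only to bound sums with non-negative coefficients from above, which is why deletions do no harm.

\begin{proposition}
\label{Prop:Heavy}
There is an event $\Omega$, determined by $R$ and of probability at least $1-ne^{-n^{1/50}}$, on which the following holds for every $G$ satisfying~\eqref{Eq:Model}, every $U$ with $N:=|U|\geq n^{1/50}$, and every run of Algorithm~\ref{Algo:Screen}. At each stage $i$ with $d_i\geq128b^2|S\cap U|$, fewer than $N^{0.47}$ of the rows of $P$ indexed by $S\cap U$ are heavy.
\end{proposition}

Together, these results give a dichotomy. If some residual retains much of the clique, then the clique stands out in the otherwise small array $F$. If not, then the clique survives in the weights while their norms decrease. To measure the progress made in either case, define
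\[
\rho(U):=\frac{|S\cap U|}{|U|^{1/2}}
\]
for non-empty $U\subseteq[n]$, and call a set $W$ \emph{rich} if $|S\cap W|\geq\max\{2L,|W|/(6144b^2)\}$.

\begin{proposition}
\label{Prop:Screen}
Let $|U|\geq n^{1/50}$ and $\rho(U)\geq C_0\sqrt{\log n}$. Suppose that $\Omega$ occurs, and that~\eqref{Eq:Flat} holds at every stage of a run of Algorithm~\ref{Algo:Screen} on $U$. Then the output contains a set $W$ that either is rich or satisfies $\rho(W)\geq|U|^{1/100}\rho(U)$.
\end{proposition}

Finally, consider the version of the problem in which one random vertex of $S$ is revealed and $S$ must be identified exactly. \citet{Steinhardt2017} showed that its information-theoretic threshold is $\sqrt n$ up to logarithmic factors, even without deletions. The following corollary attains this threshold efficiently against the full adversary.

\begin{cor}
\label{Cor:Hint}
Under the conditions of Theorem~\ref{Thm:Main}, let $u$ be uniformly distributed on $S$, independently of everything else. With probability at least $1-n^{-1}-2nL/k^2$, the set $S$ is the unique member of $\mathcal{L}$ that contains $u$.
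\end{cor}

\section{Proofs of theoretical results}\label{s:proofs}

Since $N\geq n^{1/50}$ and $n$ is large, any fixed positive power of $N$ exceeds any fixed power of $b\log n$. We use this without further comment.

\begin{proof}[Proof of Lemma~\ref{Lem:Count}]
We first bound the effect of rounding. Let $y\in\Gamma$ and $x\in\mathbb{R}$, and let $\bar x$ be the point of $[-p,1-p]$ nearest to $x$. Then $|y-\bar x|\leq\min\{1,|y-x|\}$ and $|\bar x-\tau(x)|\leq1/(4N^2)$, so $(y-\tau(x))^2\leq(y-x)^2+N^{-2}$. Hence, for every $w\in\mathbb{R}^U$,
\begin{equation}
\label{Eq:Drop}
\|H_a\|^2-\|Y_a-\tau(P_a+w)\|^2\geq2\langle H_a,w\rangle-\|w\|^2-N^{-1}.
\end{equation}

A reset reduces the error of its row by
\[
\|P_a^+\|^2-2\langle Y_a,P_a^+\rangle>\frac{\|P_a^+\|^2}2>\frac d{4b^2}.
\]
A sparse move does not increase any error, because $\sigma_a=0$ is allowed. An accepted proposal reduces the error by at least $\lambda\nu_a\geq0$. As each row starts with error at most $d$, this proves all of the claims about individual rows.

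The total error is initially at most $Nd\leq N^2$, so there are at most $N^{1/5}$ projection moves. If $(v,y)$ satisfies~\eqref{Eq:Sparse}, then
\[
\sum_{a\in U}|\langle H_a,y\rangle|\geq\sum_{a\in U}H_{av}\langle H_a,y\rangle=N(\hat\Sigma y)_v\geq N\kappa\|y\|.
\]
Apply~\eqref{Eq:Drop} with $w=\mathrm{sgn}(\langle H_a,y\rangle)\kappa y/\|y\|$ and sum over $a$. This shows that the sparse move reduces the total error by at least $N\kappa^2-1\geq N\kappa^2/2$. There are therefore at most $2d/\kappa^2$ sparse moves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
The running time was bounded in Section~\ref{s:method}. Let $\Omega'$ be the event that $R$ has no all-ones $L\times L$ submatrix, and that every column sum of $R$ is at most $k-k/(2b)$. Since $p\leq e^{-1/b}$, a union bound and~\eqref{Eq:Hoeffding} give
\[
1-\mathbb{P}(\Omega')\leq n^{2L}e^{-L^2/b}+ne^{-k/(2b^2)}\leq n^{-L}+ne^{-k/(2b^2)}.
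\]
Let $\Omega''$ be the event that~\eqref{Eq:Flat} holds in all of the polynomially many calls to Algorithm~\ref{Algo:Fit}. By Propositions~\ref{Prop:Flat} and~\ref{Prop:Heavy}, the event $\Omega\cap\Omega'\cap\Omega''$ has probability at least $1-1/(2n)$. We work on this event.

We claim that one of $\mathcal{U}_1,\ldots,\mathcal{U}_{200}$ contains a rich set. Suppose not. The set $U_0:=[n]$ satisfies the conditions of Proposition~\ref{Prop:Screen}, so there exists $U_1\in\mathcal{U}_1$ with $\rho(U_1)\geq n^{1/100}\rho(U_0)$. Every non-empty $U$ satisfies $|U|\geq\rho(U)^2$, so any set with $\rho(U)\geq\rho(U_1)$ again satisfies those conditions. By induction, there exist $U_r\in\mathcal{U}_r$ with
\[
\rho(U_{r+1})\geq|U_r|^{1/100}\rho(U_r)\geq\rho(U_r)^{51/50},\qquad r\in[199].
\]
Since $(51/50)^{199}>50$, we obtain $\rho(U_{200})>n^{1/2}$, which is impossible. This proves the claim.

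A uniformly random $L$-subset $A$ of a rich set $W$ lies in $S$ with probability at least
\[
\Bigl(\frac{|S\cap W|-L}{|W|}\Bigr)^L\geq(2^{14}b^2)^{-L}.
\]
Thus some draw satisfies $A\subseteq S$, except with conditional probability at most $e^{-n}$. For that draw, $S\subseteq Z$, and $|Z\setminus S|<L$ by~\eqref{Eq:Model} and the definition of $\Omega'$. Every $v\in Z\setminus S$ has $\sum_{u\in Z}G_{uv}\leq k-k/(2b)+L<k$. Hence $Z'=S$, and $S\in\mathcal{L}_0$.

Now let $S'\neq S$ be any $k$-clique of $G$. A vertex of $S'\setminus S$ is adjacent to all of $S\cap S'$, so $|S\cap S'|\leq k-k/(2b)$, and therefore $|S'\setminus S|\geq L$. The submatrix of $R$ indexed by $(S\cap S')\times(S'\setminus S)$ consists of ones, so $|S\cap S'|<L$. It follows that $S\in\mathcal{L}$.

To bound $q:=|\mathcal{L}|$, let $q_v$ be the number of members of $\mathcal{L}$ that contain $v$. By Cauchy--Schwarz and the definition of $\mathcal{L}$,
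\[
(qk)^2=\Bigl(\sum_{v\in[n]}q_v\Bigr)^2\leq n\sum_{v\in[n]}q_v^2\leq n(qk+q^2L).
\]
Since $k^2\geq2nL$, this rearranges to the stated bound, which holds in every run.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Flat}]
Condition on the state of the algorithm at a moment when projections are about to be drawn. No sparse move is available. Hence, for each $s\in[\ell]$, the $s$ largest absolute values in any row of $\hat\Sigma$ sum to less than $\kappa s^{1/2}$, and the $s$th largest is less than $\kappa s^{-1/2}$. In particular, each row has fewer than $\ell$ entries of absolute value at least $\eta:=\kappa\ell^{-1/2}\leq\kappa N^{-1/5}$.

Let $j\in\{0,\ldots,5\}$, let $T'$ be uniformly distributed on $U^j$, and write $\zeta_j:=\sum_{s=1}^\ell s^{-j/2}$. For every unit vector $u\in\mathbb{R}^U$ and every $x\in[-1,1]^U$, we have
\begin{equation}
\label{Eq:Frame}
\mathbb{E}\langle u,x\circ H_{T'}\rangle^2=\sum_{v,v'\in U}u_vx_vu_{v'}x_{v'}(\hat\Sigma_{vv'})^j\leq\kappa^j\zeta_j+\eta^j\|x\|^2.
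\end{equation}
Indeed, the symmetric matrix with entries $|\hat\Sigma_{vv'}|^j\mathbf{1}\{|\hat\Sigma_{vv'}|\geq\eta\}$ has row sums, and hence operator norm, at most $\kappa^j\zeta_j$. The remaining pairs $(v,v')$ contribute at most $\eta^j(\sum_v|u_vx_v|)^2\leq\eta^j\|x\|^2$.

Fix $a\in U$, let $T$ be uniformly distributed on $U^5$, and put $f_a:=\mathbb{E}F(a,T)^2$. For $J\subseteq[5]$, let $T_J$ be the corresponding subtuple, and define
\[
e_J:=\mathbb{E}\bigl\|\mathbb{E}\{F(a,T)H_T\mid T_J\}\bigr\|^2.
\]
If $z,z'\in[m]^5$ agree exactly on $J$, then $T_z$ and $T_{z'}$ share their entries in $J$ and are otherwise independent. The expected inner product of the terms of $m^5D_a$ indexed by $z$ and $z'$ is then $e_J$. There are at most $m^{10-|J|}$ such pairs, so
\begin{equation}
\label{Eq:Ustat}
\mathbb{E}\|D_a\|^2\leq\sum_{J\subseteq[5]}m^{-|J|}e_J.
\end{equation}
To bound $e_J$, put $j:=5-|J|$ and $x:=H_{T_J}$. By Cauchy--Schwarz and~\eqref{Eq:Frame}, for every unit vector $u$,
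\[
\bigl\langle u,\mathbb{E}\{F(a,T)H_T\mid T_J\}\bigr\rangle^2\leq\mathbb{E}\{F(a,T)^2\mid T_J\}\bigl(\kappa^j\zeta_j+\eta^j\|x\|^2\bigr).
\]
If $j=5$, then $\eta^j\|x\|^2=\eta^5N\leq\kappa^5$. If $j\leq4$, then $\|x\|^2\leq d\leq m^5$ by Lemma~\ref{Lem:Count}, and so $m^{j-5}\eta^j\|x\|^2\leq(m\eta)^j\leq(2\kappa)^j$. Moreover, $\zeta_j\leq3$ for $j\geq3$, while $\zeta_j\leq\ell\leq2m^3$ for $j\leq2$, so $m^{j-5}\zeta_j\leq3$ in all cases. Taking the supremum over $u$ and then the expectation, we find that $m^{-|J|}e_J\leq4(2\kappa)^jf_a$. By~\eqref{Eq:Ustat} and the binomial theorem,
\begin{equation}
\label{Eq:Second}
\mathbb{E}\|D_a\|^2\leq4(1+2\kappa)^5f_a=\Lambda f_a.
\end{equation}

Next, $t\lfloor t\rfloor_\theta\geq\lfloor t\rfloor_\theta^2$ for all $t\in\mathbb{R}$, and each non-zero entry of $F$ has absolute value at least $\theta$. Since $m^5\leq32d$, it follows that
\begin{equation}
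\label{Eq:First}
\mathbb{E}\langle H_a,D_a\rangle\geq f_a\qquad\text{and}\qquad\lambda\,\mathbb{E}\nu_a\leq\frac{\lambda m^5f_a}{\theta^2}\leq\frac{f_a}{2\Lambda}.
\end{equation}
Whether or not row $a$ accepts, its contribution to the gain is at least the proposed reduction in its error minus $\lambda\nu_a$. By~\eqref{Eq:Drop} with $w=D_a/\Lambda$, together with~\eqref{Eq:Second} and~\eqref{Eq:First}, the expected gain of one projection is at least
\[
\sum_{a\in U}\Bigl(\frac{2f_a}\Lambda-\frac{f_a}\Lambda-\frac1N-\frac{f_a}{2\Lambda}\Bigr)=\frac{\|F\|^2}{2\Lambda N^5}-1.
\]
If~\eqref{Eq:Flat} fails for the current $F$, then this is at least $2N^{9/5}$. The gain lies in $[0,N^2]$, so it is then at least $N^{9/5}$ with probability at least $N^{-1/5}$. The probability that all $n$ projections fall short is at most $(1-N^{-1/5})^n\leq e^{-n^{4/5}}$. By Lemma~\ref{Lem:Count}, projections are drawn on at most $n$ occasions, and the result follows.
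\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Heavy}]
We use the families $\mathfrak{P}(U,d)$ from Lemma~\ref{Lem:Description} below, which depend on neither $G$ nor $R$. Fix $U$ and a stage $i$, and write $d:=d_i$. Fix $\mathcal{P}\in\mathfrak{P}(U,d)$. If $i\geq1$, then also fix $\mathcal{P}'\in\mathfrak{P}(U,2d)$ and let $\mathcal{M}:=\{0\}\cup\{bx^+:x\in\mathcal{P}'\}$. If $i=0$, then let $\mathcal{M}$ consist of the all-ones vector. In either case, $\mathcal{M}\subseteq[0,1]^U$ and
\[
|\mathcal{M}||\mathcal{P}|\leq(1+e^{12d/\kappa^2})e^{6d/\kappa^2}\leq e^{19d/\kappa^2}\leq e^{d/(128b^2)}.
\]
Call $a\in S\cap U$ \emph{exceptional} if there exist $w\in\mathcal{M}$ and $x\in\mathcal{P}$ such that
\begin{equation}
\label{Eq:Exceptional}
\|x^+\|^2>\frac d{2b^2}\qquad\text{and}\qquad\sum_{v\in U\setminus S}w_vx_v^+(R_{av}-p)\geq\frac{\|x^+\|^2}8.
\end{equation}
For fixed $w$ and $x$, we have $\|w\circ x^+\|\leq\|x^+\|$, so by~\eqref{Eq:Hoeffding} the probability of~\eqref{Eq:Exceptional} is at most $e^{-d/(64b^2)}$. Hence each $a$ is exceptional with probability at most $e^{-d/(128b^2)}$, and these events are independent, as they concern different rows of $R$. With $h:=\lceil N^{0.47}\rceil$, the probability that at least $h$ vertices are exceptional is therefore at most
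\[
n^he^{-hd/(128b^2)}\leq\exp\Bigl(N\log n-\frac{N^{1.42}}{128b^2}\Bigr).
\]
For a given $N$, the number of choices of $(U,i,\mathcal{P},\mathcal{P}')$ is at most $\exp(82N^{7/5}\log n)$. The product of these two bounds is at most $e^{-N}$. Let $\Omega$ be the event that fewer than $h$ vertices are exceptional for every $N\geq n^{1/50}$ and every such choice. Summing over $N$ gives the stated bound on $\mathbb{P}(\Omega)$.

Now consider stage $i$ of any run, and suppose that $d\geq128b^2|S\cap U|$. By Lemma~\ref{Lem:Description}, there is a choice of $\mathcal{P}$ and $\mathcal{P}'$ for which $P_a\in\mathcal{P}$ and $M^{(i)}_a\in\mathcal{M}$ for all $a\in U$. Let $a\in S\cap U$ be heavy, and put $x:=P_a$ and $w:=M_a^{(i)}$. No reset applies when Algorithm~\ref{Algo:Fit} stops, so
\[
\sum_{v\in U}w_vx_v^+(G_{av}-p)=\langle Y_a,x^+\rangle\geq\frac{\|x^+\|^2}4.
\]
Since $\|x^+\|^2>d/(2b^2)\geq64|S\cap U|$, the terms with $v\in S$ contribute at most $|S\cap U|^{1/2}\|x^+\|\leq\|x^+\|^2/8$. In the remaining terms, the coefficients $w_vx_v^+$ are non-negative and $G_{av}\leq R_{av}$. Thus~\eqref{Eq:Exceptional} holds, and $a$ is exceptional. On $\Omega$, there are at most $h-1<N^{0.47}$ such vertices.
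\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Screen}]
Write $N:=|U|$, $Q:=S\cap U$ and $q:=|Q|$, so that $q\geq C_0\sqrt{N\log n}$. Let $I$ be the least $i\geq0$ with $d_i<\max\{N^{19/20},128b^2q\}$. Every stage $i<I$ is carried out, and Proposition~\ref{Prop:Heavy} applies to it. Let $H^{(i)}$ and $\theta_i$ denote the final residual and the value of $\theta$ at stage $i$, and put $\gamma_i:=2^{-i/12}/(72b)$. Since $\theta_i\leq16\kappa(\Lambda d_i\log n)^{1/2}$, the definition of $C_0$ ensures that
\begin{equation}
\label{Eq:Gamma}
q\gamma_i^6\geq2\theta_i\quad\text{for all $i<I$,}\qquad\text{and}\qquad b\sum_{i=0}^\infty\gamma_i\leq\frac14.
\end{equation}
We consider two cases.

\emph{Case 1: $\sum_{a,v\in Q}H^{(i)}_{av}\geq\gamma_iq^2$ for some $i<I$.} Drop the index $i$. We discard the non-negative terms with $v\notin Q$, and then use Jensen's inequality and~\eqref{Eq:Gamma}, to obtain
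\[
\sum_{a\in Q}\sum_{T\in Q^5}\langle H_a,H_T\rangle=\sum_{v\in U}\Bigl(\sum_{a\in Q}H_{av}\Bigr)^6\geq q(\gamma q)^6\geq2\theta q^6.
\]
The rounding in~\eqref{Eq:F} changes each of the $q^6$ terms by at most $\theta$. Hence
\begin{equation}
\label{Eq:Signal}
\sum_{T\in Q^6}F_6(T)\geq\theta q^6\geq(6\Lambda)^{1/2}N^{19/40}\cdot N^3\rho(U)^6.
\end{equation}
Let $\rho_*$ be the largest value of $\rho$ among the output sets, and put $\beta:=\rho_*(1+\log N)^{1/2}$. By Lemma~\ref{Lem:Level} below, for every $j\in[6]$ and $T\in U^{j-1}$,
\[
\sum_{v\in Q}F_j(T,v)\leq\beta\|F_j(T,\cdot)\|=\beta F_{j-1}(T).
\]
Applying this for $j=6,\ldots,1$ in turn, and then using~\eqref{Eq:Flat}, we find that the left-hand side of~\eqref{Eq:Signal} is at most $\beta^6\|F\|\leq\beta^6(6\Lambda)^{1/2}N^{17/5}$. Consequently,
\[
\rho_*^6\geq\frac{N^{3/40}}{(1+\log N)^3}\,\rho(U)^6\geq N^{6/100}\rho(U)^6,
\]
as required.

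\emph{Case 2: $\sum_{a,v\in Q}H^{(i)}_{av}<\gamma_iq^2$ for all $i<I$.} Define $\mu_i:=q^{-2}\sum_{a,v\in Q}M^{(i)}_{av}$, so that $\mu_0=1$. Since $Q$ is a clique, at stage $i$ we have $bY_{av}=M^{(i)}_{av}$ for $a,v\in Q$. For these entries, therefore,
\[
1\geq bP^+_{av}\geq bP_{av}=M^{(i)}_{av}-bH^{(i)}_{av}.
\]
By Proposition~\ref{Prop:Heavy}, fewer than $N^{0.47}$ of the rows indexed by $Q$ are set to zero when $M^{(i+1)}$ is formed. Hence
\[
\mu_{i+1}\geq\mu_i-b\gamma_i-N^{0.47}/q,\qquad i<I.
\]
As $I\leq1+\log_2N$ and $q\geq N^{1/2}$, it follows from~\eqref{Eq:Gamma} that $\mu_I\geq1/2$. Choose $a\in Q$ with $\sum_{v\in Q}M^{(I)}_{av}\geq q/2$, and let $W:=\{v\in U:M^{(I)}_{av}\geq1/4\}$. This is one of the output sets. Since $M_a^{(I)}\in[0,1]^U$ and $\|M_a^{(I)}\|^2\leq d_I$, we have
\[
|S\cap W|\geq q/3\geq2L\qquad\text{and}\qquad|W|\leq16d_I.
\]
If $d_I<128b^2q$, then $W$ is rich. Otherwise $d_I<N^{19/20}$, and then $\rho(W)\geq N^{1/40}\rho(U)/12\geq N^{1/100}\rho(U)$.
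\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Hint}]
If $S\in\mathcal{L}$, then each of the at most $2n/k$ other members of $\mathcal{L}$ contains fewer than $L$ vertices of $S$. The conditional probability that $u$ belongs to one of them is at most $2nL/k^2$.
\end{proof}

\begin{lemma}
\label{Lem:Description}
For $U$ and $d$ as in Section~\ref{ss:fit}, there is a family $\mathfrak{P}(U,d)$ of subsets of $\Gamma^U$, depending only on $(n,b,U,d)$, such that
\[
\log|\mathfrak{P}(U,d)|\leq40N^{7/5}\log n\qquad\text{and}\qquad\log|\mathcal{P}|\leq6d/\kappa^2\quad\text{for all $\mathcal{P}\in\mathfrak{P}(U,d)$,}
\]
and with the following property. For every valid $Y$ and every run of Algorithm~\ref{Algo:Fit}, some $\mathcal{P}\in\mathfrak{P}(U,d)$ contains all rows of the output $P$.
\end{lemma}

\begin{proof}
A \emph{transcript} is an ordered list of at most $2d/\kappa^2$ sparse items and at most $N^{1/5}$ projection items. A sparse item is a vector $y\in\{-1,0,1\}^U$ with $1\leq\|y\|^2\leq\ell$. A projection item is a $5\times m$ array of vectors in $\{[-1,1]\cap(bN^2)^{-1}\mathbb{Z}\}^U$. A transcript has fewer than $N$ items, so the logarithm of the number of transcripts is at most
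\[
N\log3+N\ell\log(2N+1)+N^{1/5}\cdot5mN\log(2bN^2+1)\leq40N^{7/5}\log n.
\]

Given a transcript, a \emph{row record} consists of:
\begin{enumerate}
\item[(i)] an element of $\{-1,0,1\}$ for each sparse item;
\item[(ii)] at most $d/\lambda$ triples, each made up of a projection item, an index $z\in[m]^5$ and an integer in $[-N,N]$;
\item[(iii)] at most $4b^2$ elements of $[N]$.
\end{enumerate}
There are fewer than $n^3$ possible triples, so the logarithm of the number of row records is at most
\[
\frac{2d}{\kappa^2}\log3+\frac{3d}\lambda\log n+4b^2\log(N+1)\leq\frac{6d}{\kappa^2}.
\]

A transcript and a row record determine a vector in $\Gamma^U$, as follows. Start from zero and carry out the updates of Section~\ref{ss:fit} in the order of the transcript. Take $\sigma_a$ from~(i). In a projection move, take the vectors $H_{t_{ij}}$ from the projection item and the non-zero values of $F(a,T_z)/\theta$ from~(ii), all other values being zero. Remove the positive part at the start of each pass listed in~(iii). This recipe makes no reference to $Y$. Let $\mathcal{P}$ be the set of vectors obtained from one transcript as the row record varies, and let $\mathfrak{P}(U,d)$ be the family of all such sets.

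Given a run, form the transcript that lists the vector $y$ of each sparse move and the current rows $H_{t_{ij}}$ of each projection move. By Lemma~\ref{Lem:Count} and the bound $|F|/\theta\leq N$, this is a valid transcript, and the history of each row is a valid row record. Here a rejected proposal contributes no triples, and so leaves the row unchanged. The result follows.
\end{proof}

\begin{lemma}
\label{Lem:Level}
Let $\phi\in[0,\infty)^U$, where $|U|=N$. Order $U$ by decreasing value of $\phi$, and let $W_s$ consist of the first $s$ elements. Then
\[
\sum_{v\in S\cap U}\phi_v\leq(1+\log N)^{1/2}\,\|\phi\|\max_{s\in[N]}\rho(W_s).
\]
\end{lemma}

\begin{proof}
Let $\phi_{(1)}\geq\cdots\geq\phi_{(N)}$ be the ordered entries, let $\phi_{(N+1)}:=0$, and write $\bar\rho$ for the maximum in the statement. Summation by parts gives
\[
\sum_{v\in S\cap U}\phi_v=\sum_{s=1}^N(\phi_{(s)}-\phi_{(s+1)})|S\cap W_s|\leq\bar\rho\sum_{s=1}^N\phi_{(s)}\bigl(\sqrt s-\sqrt{s-1}\bigr)\leq\bar\rho\sum_{s=1}^N\frac{\phi_{(s)}}{\sqrt s},
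\]
and the result follows from Cauchy--Schwarz.
\end{proof}

\begin{thebibliography}{99}
\bibitem[{Alon et al.(1998)}]{AKS1998}Alon, N., Krivelevich, M. and Sudakov, B. (1998) Finding a large hidden clique in a random graph. \emph{Random Structures Algorithms}, \textbf{13}, 457--466.
\bibitem[{Berthet and Rigollet(2013)}]{BR2013}Berthet, Q. and Rigollet, P. (2013) Complexity theoretic lower bounds for sparse principal component detection. \emph{Proc. COLT}.
\bibitem[{B{\l}asiok et al.(2024)}]{BBKS2024}B{\l}asiok, J., Buhai, R.-D., Kothari, P. K. and Steurer, D. (2024) Semirandom planted clique and the restricted isometry property. \emph{Proc. FOCS}.
\bibitem[{Blum and Spencer(1995)}]{BS1995}Blum, A. and Spencer, J. (1995) Coloring random and semi-random $k$-colorable graphs. \emph{J. Algorithms}, \textbf{19}, 204--234.
\bibitem[{Blumer et al.(1987)}]{BEHW1987}Blumer, A., Ehrenfeucht, A., Haussler, D. and Warmuth, M. K. (1987) Occam's razor. \emph{Inform. Process. Lett.}, \textbf{24}, 377--380.
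\bibitem[{Buhai et al.(2023)}]{BKS2023}Buhai, R.-D., Kothari, P. K. and Steurer, D. (2023) Algorithms approaching the threshold for semi-random planted clique. \emph{Proc. STOC}.
\bibitem[{Chan et al.(2016)}]{CPR2016}Chan, S. O., Papailiopoulos, D. and Rubinstein, A. (2016) On the approximability of sparse PCA. \emph{Proc. COLT}.
\bibitem[{Charikar et al.(2017)}]{CSV2017}Charikar, M., Steinhardt, J. and Valiant, G. (2017) Learning from untrusted data. \emph{Proc. STOC}.
\bibitem[{Feige(2021)}]{Feige2021}Feige, U. (2021) Introduction to semirandom models. In Roughgarden, T. (Ed.) \emph{Beyond the Worst-Case Analysis of Algorithms}. Cambridge University Press, Cambridge.
\bibitem[{Feige and Kilian(2001)}]{FK2001}Feige, U. and Kilian, J. (2001) Heuristics for semirandom graph problems. \emph{J. Comput. System Sci.}, \textbf{63}, 639--671.
\bibitem[{Frieze and Kannan(1999)}]{FK1999}Frieze, A. and Kannan, R. (1999) Quick approximation to matrices and applications. \emph{Combinatorica}, \textbf{19}, 175--220.
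\bibitem[{Gataric et al.(2020)}]{GWS2020}Gataric, M., Wang, T. and Samworth, R. J. (2020) Sparse principal component analysis via axis-aligned random projections. \emph{J. Roy. Statist. Soc., Ser. B}, \textbf{82}, 329--359.
\bibitem[{Guruswami and Wang(2025)}]{GW2025}Guruswami, V. and Wang, H.-P. (2025) Semirandom planted clique via 1-norm isometry property. \emph{Proc. IPCO}.
\bibitem[{H\'ebert-Johnson et al.(2018)}]{HKRR2018}H\'ebert-Johnson, \'U., Kim, M. P., Reingold, O. and Rothblum, G. N. (2018) Multicalibration: calibration for the (computationally-identifiable) masses. \emph{Proc. ICML}.
\bibitem[{Hoeffding(1963)}]{Hoeffding1963}Hoeffding, W. (1963) Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, \textbf{58}, 13--30.
\bibitem[{Jerrum(1992)}]{Jerrum1992}Jerrum, M. (1992) Large cliques elude the Metropolis process. \emph{Random Structures Algorithms}, \textbf{3}, 347--359.
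\bibitem[{Kothari et al.(2026)}]{KLPR2026}Kothari, P., Louis, A., Paul, R. and Raghavendra, P. (2026) Improved certificates for independence number in semirandom hypergraphs. \emph{arXiv preprint}, arXiv:2603.08693.
\bibitem[{Ku\v{c}era(1995)}]{Kucera1995}Ku\v{c}era, L. (1995) Expected complexity of graph partitioning problems. \emph{Discrete Appl. Math.}, \textbf{57}, 193--212.
\bibitem[{Kunisky and Mao(2026)}]{KM2026}Kunisky, D. and Mao, S. (2026) Improved polynomial-time algorithms for detecting and recovering planted $\Theta(\sqrt n)$-cliques. \emph{arXiv preprint}, arXiv:2609.24780.
\bibitem[{McKenzie et al.(2020)}]{MMT2020}McKenzie, T., Mehta, H. and Trevisan, L. (2020) A new algorithm for the robust semi-random independent set problem. \emph{Proc. SODA}.
\bibitem[{Steinhardt(2017)}]{Steinhardt2017}Steinhardt, J. (2017) Does robustness imply tractability? A lower bound for planted clique in the semi-random model. \emph{arXiv preprint}, arXiv:1704.05120.
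\bibitem[{Trevisan et al.(2009)}]{TTV2009}Trevisan, L., Tulsiani, M. and Vadhan, S. (2009) Regularity, boosting, and efficiently simulating every high-entropy distribution. \emph{Proc. CCC}.
\end{thebibliography}

\end{document}
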